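\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\gam}{\gamma}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Vol}{Vol}

\title[Trace fields of Dehn fillings]{Trace fields of Dehn fillings and Galois orbits on canonical components}
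\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a one-cusped hyperbolic $3$-manifold. For all but finitely many slopes $\gam$, we determine which points of the canonical component are Galois conjugate to the holonomy character of the Dehn filling $M_\gam$. This gives an exact formula for the degree of the invariant trace field of $M_\gam$ in terms of the Culler--Shalen norm. We show that the Galois group of this field is not solvable, and that it is symmetric or alternating when $M$ satisfies a good reduction condition, as the figure-eight knot complement does. For knots, under a condition on the peripheral eigenvalues, we prove for all but finitely many primes a conjecture of Chinburg, Reid and Stover on the ramification of the quaternion algebras of Dehn surgeries. We do not assume Lehmer's conjecture.
\end{abstract}

\maketitle

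%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:Intro}
%%%%%%%%%%%%%%%%%%%%

Let $M$ be an orientable hyperbolic $3$-manifold of finite volume with one cusp. All but finitely many of its Dehn fillings $M_\gam$ are hyperbolic, and so each has a trace field and a quaternion algebra. Chinburg, Reid and Stover \cite{CRS} asked how these invariants depend on $M$, and studied the algebras as specializations of a single algebra on the canonical component of the character variety. Their methods treat all algebraic points of this curve alike. As they point out in \cite[\S 6.2]{CRS}, to go further one must understand how the Dehn filling characters lie among the algebraic points. In this paper we determine the Galois conjugates of these characters, and apply the result to degrees, Galois groups and ramification.

We need some notation. Let $H\cong\Z^2$ be the peripheral subgroup of $\pi_1(M)$, written additively, and call its primitive elements \emph{slopes}. The character of a representation $\rho$ into $\PSL_2(\C)$ is the function $\tr^2\rho$. Let $Y$ be the component of the $\PSL_2(\C)$ character variety that contains the complete structure, and let $k$ be its field of constants. The \emph{Culler--Shalen norm} $\|\gam\|$ is the degree of the function $\tr^2(\gam)$ on $Y$. We write $\chi_\gam$ for the holonomy character of $M_\gam$. Its values generate the invariant trace field $k_\gam$ of $M_\gam$ \cite[Ch.\ 3]{MR}.

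The smooth projective model of $Y$ has a double cover $D$ on which the squared eigenvalue $\xi_\alpha$ of each $\alpha\in H$ is a rational function. For all but finitely many slopes, $\chi_\gam$ lies under a point $z_\gam\in D$ with $\xi_\gam(z_\gam)=1$ (see \S\ref{ssec:facts}). There are two visible reasons why another zero $z$ of $\xi_\gam-1$ might fail to be Galois conjugate to $z_\gam$. First, $z$ may be one of the finitely many \emph{torsion points}, those at which every $\xi_\alpha$ is a root of unity. Second, $\xi_\gam$ may be a proper power, in which case $\xi_\gam-1$ factors. So let $e(\gam)$ be the largest $e$ such that $\xi_\gam$ is an $e$-th power in $\C(D)$, and let $\eta_\gam$ be the $e(\gam)$-th root of $\xi_\gam$ with $\eta_\gam(z_\gam)=1$. Set
\[
Z_\gam=\{z\in D\ :\ \eta_\gam(z)=1 \text{ and $z$ is not a torsion point}\},
\]
and let $\Omega_\gam$ be the image of $Z_\gam$ in $Y$. Our main result says that there is no third reason.

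\begin{thm}\label{thm:Main}
Let $M$ be a one-cusped hyperbolic $3$-manifold and $L\subset\C$ any number field. The following hold for all but finitely many slopes $\gam$.
\begin{enumerate}
\item Every character in $\Omega_\gam$ is conjugate to $\chi_\gam$ under $\Gal(\Qb/L)$.
\item We have
\[
[k_\gam:\Q]=c(\gam)\,\|\gam\|-c'(\gam),
\]
where $c(\gam)>0$ and $c'(\gam)\ge0$ depend only on the class of $\gam$ modulo a fixed subgroup of finite index in $H$. If $e(\gam)=1$, then $c(\gam)=[k:\Q]/2$.
\end{enumerate}
\end{thm}

Hodgson proved that $[k_\gam:\Q]\to\infty$; see also \cite{LongReid}. Garoufalidis and Jeon \cite{GJ} showed that Lehmer's conjecture implies that the degree lies between two constant multiples of $\|\gam\|$. Using Dimitrov's theorem \cite{Dimitrov}, they obtained the same bounds unconditionally for slopes bounded away from the edge slopes of the $A$-polynomial. Exact formulas were known for special families, such as the twist knots \cite{HS} and other one-parameter families of fillings of the Whitehead link \cite{FG}.

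Theorem \ref{thm:Main} identifies the set on which the Galois group acts, and we can then ask which group it is. In \S\ref{ssec:good} we define what it means for $M$ to have \emph{good reduction}. Roughly, the relevant factor of the $A$-polynomial should be defined over $\Q$ and remain irreducible and non-degenerate modulo every prime.

\begin{thm}\label{thm:Galois}
Let $M$ be a one-cusped hyperbolic $3$-manifold, and let $\mathcal G_\gam$ be the Galois group of the normal closure of $k_\gam$ over $\Q$. The following hold for all but finitely many slopes $\gam$.
\begin{enumerate}
\item The group $\mathcal G_\gam$ is not solvable.
\item If $M$ has good reduction, then $\mathcal G_\gam$ is the symmetric or the alternating group of degree $[k_\gam:\Q]$. In particular, the only proper subfield of $k_\gam$ is $\Q$.
\end{enumerate}
\end{thm}

We now return to quaternion algebras. Let $K\subset S^3$ be a hyperbolic knot with meridian $\mu$ and longitude $\lambda$. Let $\wt C$ be the smooth projective model of a canonical component of its $\SL_2(\C)$ character variety, and let $A$ be the canonical quaternion algebra of \cite{CRS} over the function field of $\wt C$. Let $S_K$ be the set of primes $p$ such that, for some embedding of the field of constants in $\Q_p$, the algebra $A$ specializes to a division algebra at some point of $\wt C(\Q_p)$. When the field of constants is $\Q$, this is the set produced in the proof of \cite[Thm.\ 1.1(3)]{CRS}. For knots where $A$ does not extend to an Azumaya algebra over $\wt C$, Conjecture 6.7 of \cite{CRS} predicts that each of these primes is seen by a Dehn surgery.

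\begin{thm}\label{thm:Ram}
Let $K$ be a hyperbolic knot, and suppose there is no prime $\ell$ for which $\xi_\mu$ and $\xi_\lambda$ are both $\ell$-th powers in $\C(D)$. Then for all but finitely many $p\in S_K$ there are infinitely many slopes $\gam$ such that the quaternion algebra of $M_\gam$ over its trace field ramifies at a place above $p$. If $A$ does not extend to an Azumaya algebra over $\wt C$, these primes have positive density.
\end{thm}

Rouse \cite{Rouse1,Rouse2} found infinitely many ramified primes for the knot $7_4$ and for a family of twist knots, using the orbifold surgeries $(d,0)$. The surgeries in Theorem \ref{thm:Ram} are manifolds.

For the figure-eight knot our results take the following form.

\begin{thm}\label{thm:Fig8}
Let $M$ be the figure-eight knot complement, $\gam=p\mu+q\lambda$, and $n=\max(|p|,4|q|)$. The following hold for all but finitely many slopes.
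\begin{enumerate}
\item The degree $d$ of $k_\gam$ is
\[
d=\begin{cases}
n-1 & \text{if } p\equiv\pm1 \pmod 6,\\
n-2 & \text{if } p\equiv 3 \pmod 6,\\
n/2 & \text{if } p\equiv 2 \pmod 4,\\
n/2-1 & \text{if } p\equiv 0 \pmod 4.
\end{cases}
\]
\item The group $\mathcal G_\gam$ is $S_d$ or $A_d$.
\item If $p\equiv\pm1\pmod 6$, then the character of every irreducible representation $\pi_1(M_\gam)\to\PSL_2(\C)$ is Galois conjugate to $\chi_\gam$.
\end{enumerate}
\end{thm}

The manifolds in part (3) are thus Galois rigid in the sense of \cite{BMRS}. For the orbifold surgeries of prime order at least $5$, Galois rigidity is proved in \cite{BR}.

Theorem \ref{thm:Main} rests on a result about lacunary polynomials. Let $F(x,y)$ be a Laurent polynomial whose coefficients are algebraic integers and whose Newton polygon has non-empty interior. We call $F$ \emph{tempered} if the coefficients at the vertices of the polygon, and the roots of the edge polynomials, are roots of unity. We call $F$ \emph{stably irreducible} if $F(x^m,y^m)$ is irreducible in $\C[x^{\pm1},y^{\pm1}]$ for all $m\ge1$.

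\begin{thm}\label{thm:Arith}
Let $F$ be tempered and stably irreducible, and let $L$ be a number field containing its coefficients. For all but finitely many pairs of coprime integers $(a,b)$, the roots of $F(t^a,t^b)$ that are not roots of unity are simple and are conjugate to one another over $L$.
\end{thm}

Schinzel \cite{Schinzel} described the non-reciprocal factors of such polynomials over $\Q$. The $A$-polynomial is reciprocal, and for reciprocal factors one has upper bounds on their number \cite{Dimitrov} and, in examples, irreducibility under Lehmer's conjecture \cite{FG}. Two features of Theorem \ref{thm:Arith} are needed for our applications. The exceptional set is finite, so $\gam$ may approach a boundary slope. Also, $L$ is arbitrary, which is needed because we have no control over $k$.

The proof has two steps. We first show that any two large Galois orbits of roots have nearly proportional power sums. This is a quantitative form of the variational argument of Szpiro--Ullmo--Zhang \cite{SUZ}, carried out with Gram determinants as in Berman--Boucksom \cite{BB}, on a Kummer cover of the curve $F=0$ that depends on the exponent. We then show that an integral combination of orbits with small power sums is supported on roots of unity. The use of Frobenius congruences in such problems goes back to Dobrowolski \cite{Dob} and is central to \cite{Dimitrov}. Here we use all of the congruences at once, together with the sparse recurrence that $F$ imposes on the power sums.

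\begin{rem}
We give no bound for the finite exceptional sets, and we do not decide between the symmetric and alternating groups. We do not know whether the hypothesis on $\xi_\mu$ and $\xi_\lambda$ in Theorem \ref{thm:Ram} is necessary.
\end{rem}

%%%%%%%%%%%%%%%%%%%%
\section{Canonical components and eigenvalues}\label{sec:Curves}
%%%%%%%%%%%%%%%%%%%%

In this section we attach a tempered, stably irreducible polynomial to $M$. Throughout the paper $\Qb$ is the algebraic closure of $\Q$ in $\C$.

\subsection{}\label{ssec:facts}

The function field of $D$ is obtained from that of $Y$ by adjoining functions $\xi_\alpha$, $\alpha\in H$, with
\[
\xi_\alpha+2+\xi_\alpha^{-1}=\tr^2(\alpha),\qquad \xi_{\alpha+\beta}=\xi_\alpha\xi_\beta .
\]
The covering involution $\iota$ inverts every $\xi_\alpha$. All of these objects are defined over $k$. Fix a basis $\mu,\lambda$ of $H$. We use the following known facts.

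\begin{enumerate}
\item[(a)] (Thurston; see \cite{NZ}.) There is one point $z_0\in D$ over the complete structure, and $\xi_\alpha(z_0)=1$. Let $u_\alpha$ be the branch of $\log\xi_\alpha$ vanishing at $z_0$. Then $u_\mu$ is a local coordinate, and $du_\lambda/du_\mu$ is not real at $z_0$. For all but finitely many slopes there is a point $z_\gam$ near $z_0$ with $u_\gam(z_\gam)=2\pi i$, and it lies over $\chi_\gam$. It is not a torsion point, since the core of the filling is loxodromic.

\item[(b)] (\cite[Thm.\ 3.1]{Dunfield}.) The functions $\xi_\mu$ and $\xi_\lambda$ generate $\C(D)$.

\item[(c)] (\cite{CCGLS,CL}.) The $A$-polynomial has integer coefficients, its vertex coefficients are $\pm1$, and the roots of its edge polynomials are roots of unity. Taking the product over the four changes of sign of its variables gives a polynomial with the same properties that vanishes at $(\xi_\mu,\xi_\lambda)$.

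\item[(d)] (\cite[\S\S 2.5--2.6 and Thm.\ 6.1]{Dunfield}.) On a Zariski open subset of $D$ there is a signed volume function $\Vol$, whose differential is a constant multiple of
\[
\log|\xi_\lambda|\,d\arg\xi_\mu-\log|\xi_\mu|\,d\arg\xi_\lambda .
\]
At a point over a character of a hyperbolic filling $M_\gam$, it equals $\Vol(z_\gam)$ only if that character is $\chi_\gam$.
\end{enumerate}

By (a), no $\xi_\alpha$ with $\alpha\neq0$ is constant. The theorem of Ihara, Serre and Tate \cite{Lang} then shows that $D$ has finitely many torsion points. At any other point, $\xi_\gam=1$ for at most one slope up to sign. Hence:

\medskip
\noindent $(\dagger)$ Any given finite subset of $D$ is disjoint from $Z_\gam$ for all but finitely many slopes $\gam$.
\medskip

\noindent We may therefore assume that $Z_\gam$ contains no ideal point, and that $\Omega_\gam$ contains no singular point of $Y$ and no point of another Galois conjugate of $Y$. At a non-torsion point the peripheral subgroup is diagonalizable, so a non-torsion zero of $\xi_\gam-1$ that is not ideal gives a character of $M_\gam$.

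\subsection{}\label{ssec:sat}

Extend $\alpha\mapsto u_\alpha$ linearly to $H\otimes\Q$. Let $\Lambda$ be the group of those $\alpha\in H\otimes\Q$ for which $\exp(u_\alpha)$ is the germ of a rational function on $D$, and denote this function by $\xi_\alpha$. It is defined over $\Qb$. The map $\alpha\mapsto\operatorname{div}\xi_\alpha$ is injective on $H\otimes\Q$ and integral on $\Lambda$, so $\Lambda/H$ is finite. Since $\|\gam\|=\deg\xi_\gam$, the same injectivity shows that $\|\cdot\|$ is a norm.

By construction, $\xi_\alpha$ is an $m$-th power in $\C(D)$ if and only if $\alpha\in m\Lambda$. For a slope $\gam$ with $e=e(\gam)$, the element $\gam'=\gam/e$ is thus primitive in $\Lambda$. It has order $e$ in $\Lambda/H$, and
\begin{equation}\label{eq:eta}
\eta_\gam=\zeta_e^{-1}\xi_{\gam'},\qquad \zeta_e=\exp(2\pi i/e).
\end{equation}
Conversely, if $\gam'\in\Lambda$ is primitive and has order $e$ in $\Lambda/H$, then $e\gam'$ is a slope.

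Let $x,y$ be the functions attached to a basis of $\Lambda$. By (b), $\xi=(x,y)$ maps $D$ birationally onto a curve in $\Gm^2$. Let $F$ be an irreducible equation of this curve, scaled so that one vertex coefficient is $1$.

\begin{lem}\label{lem:F}
The polynomial $F$ is tempered and stably irreducible. The curve $F=0$ is not preserved by translation by any non-trivial torsion point of $\Gm^2$.
\end{lem}

\begin{proof}
The Newton polygon has non-empty interior because no non-trivial monomial is constant on $D$. Written in terms of $x$ and $y$, the polynomial in (c) factors as $FF_1$. Each edge polynomial of $F$ divides one of $FF_1$, so its roots are roots of unity. Going around the polygon, we see that the vertex coefficients of $F$, and so those of $F_1$, are roots of unity. At each finite place the Gauss norms of $F$ and $F_1$ are then at least $1$ and have product $1$. So the coefficients of $F$ are integral.

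Since $\Lambda/m\Lambda$ injects into $\C(D)^*/(\C(D)^*)^m$, Kummer theory shows that adjoining $x^{1/m}$ and $y^{1/m}$ gives an extension of degree $m^2$. Hence $F(x^m,y^m)$ is irreducible.

For the last statement we follow Dunfield's proof of (b). A torsion translation preserving the curve induces an automorphism $\tau$ of $D$ of finite order, which multiplies each $\xi_\alpha$ by a root of unity. It preserves $d\Vol$, and so it preserves $\Vol$ because it has finite order. Infinitely many slopes satisfy $\xi_\gam\circ\tau=\xi_\gam$. For all but finitely many of these, (d) gives $\tau z_\gam\in\{z_\gam,\iota z_\gam\}$. The second possibility would make $z_\gam$ a torsion point, and the first makes the translation trivial.
\end{proof}

\subsection{Good reduction}\label{ssec:good}

We say that $M$ has \emph{good reduction} if the following hold.
\begin{enumerate}
\item[i.] We have $k=\Q$ and $2\Lambda\subset H$, and $x$ and $y$ are defined over $\Q$. In particular $F$ has coefficients in $\Z$.
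\item[ii.] For every prime $p$, the reduction of $F$ modulo $p$ is absolutely irreducible, and the differences of the exponent vectors of its monomials span $\F_p^2$.
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%
\section{Galois orbits of roots of lacunary polynomials}\label{sec:Arith}
%%%%%%%%%%%%%%%%%%%%

This section proves Theorem \ref{thm:Arith}. It is independent of \S\ref{sec:Curves}.

\subsection{}\label{ssec:setup}

Let $\Delta$ be the Newton polygon of $F$ and let $f(t)=F(t^a,t^b)$. Enlarging $L$ only strengthens the theorem, so we take $L$ to be totally imaginary and Galois over $\Q$, with group $G$ and ring of integers $O_L$. For $w\in L$ we write $|w|_\infty=\max_{g\in G}|gw|$. It suffices to show that every infinite sequence of distinct coprime pairs has a subsequence along which the theorem holds.

\medskip
\noindent\textbf{Assumptions:} After passing to a subsequence and making a monomial change of variables, we have $0<|a|\le b$, the ratio $a/b$ has a limit $\theta$, and one of the following holds:
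\begin{enumerate}
\item[(I)] $(\theta,1)$ is not perpendicular to an edge of $\Delta$;
\item[(II)] $\theta=0$.
\end{enumerate}
We put $N=b$ and take $N$ large. Implied constants may depend on $F$, $L$ and the sequence, but not on $N$.
\medskip

The linear form $\omega(i,j)=ia+jb$ is injective on $\Delta\cap\Z^2$. So the norm $\wt f\in\Z[t^{\pm1}]$ of $f$ from $L$ to $\Q$ has extreme coefficients $\pm1$, and the sum of the absolute values of its coefficients is $O(1)$. Fix an integer $J$ such that the exponents in $\wt f$ always differ by at most $JN$. Let $R$ be the set of roots of $\wt f$, which consists of $O(N)$ algebraic units. For $\psi\in\Z[t]$ let $|\psi|_R=\max_{t\in R}|\psi(t)|$.

\begin{lem}\label{lem:size}{\ }
\begin{enumerate}
\item For $t\in R$ we have $\bigl|\log|t|\bigr|\ll(\log N)/N$.
\item There is a monic $P\in\Z[x]$, independent of $N$, such that $Q(t)=P(t^{|a|})$ has degree $o(N)$ and $|Qt^n|_R\ll1$ for $1\le n\le JN$.
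\end{enumerate}
\end{lem}

\begin{proof}
In case (I), each extreme exponent of $f$ is at distance $\gg N$ from all the others. Hence $\bigl|\log|t|\bigr|\ll1/N$, and we take $P=1$.

In case (II), let $|t|\ge1$, $x=t^a$ and $y=t^b$, so that $\bigl|\log|x|\bigr|=o(1)\log|y|$. Some conjugate of $F$ vanishes at $(x,y)$. Let $P_0(x)$ be its coefficient of the highest power of $y$; the non-zero roots of $P_0$ are roots of unity. Then
\[
|P_0(x)\,y|\ll\max(|x|,|x|^{-1})^{O(1)}.
\]
If $|x|\notin[1/2,2]$, this gives $|y|\ll|y|^{o(1)}$. Then $y$ is bounded and $|x|=1+o(1)$, a contradiction. So $|x|\in[1/2,2]$ and $|P_0(x)y|\ll1$. If $|y|\ge2$, then $\bigl||x|-1\bigr|\gg1/N$, so $|P_0(x)|\ge N^{-O(1)}$ and $|y|\le N^{O(1)}$. The same argument with the lowest power of $y$ applies when $|t|\le1$. This proves (1).

For (2), choose $r$ so that every such $P_0$ divides $(x^r-1)^r$ in $\C[x^{\pm1}]$, and let $P=(x^r-1)^{rJ}$. If $|t|\ge1$, then $|Q(t)t^n|\ll|P_0(x)y|^J\ll1$. If $|t|\le1$, the bound is clear.
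\end{proof}

Since every sequence has a subsequence of the above kind, part (1) holds uniformly for all large coprime pairs, with $N=\max(|a|,|b|)$. The next lemma will also be used in positive characteristic.

\begin{lem}\label{lem:mult}
Let $F_0$ be an absolutely irreducible Laurent polynomial over a field $\kappa$, with support in $\Delta$. Let $a,b$ be coprime, and suppose that $ia+jb\in\kappa$ is not constant on the support of $F_0$. Then the number of multiple roots of $f_0=F_0(t^a,t^b)$, counted with multiplicity, is bounded in terms of $\Delta$.
\end{lem}

\begin{proof}
The polynomial $F_1=ax\,\partial_xF_0+by\,\partial_yF_0$ has support in that of $F_0$ and is not a scalar multiple of $F_0$, so the two are coprime. By B\'ezout's theorem, $\kappa[x^{\pm1},y^{\pm1}]/(F_0,F_1)$ has bounded dimension. This ring surjects onto $\kappa[t^{\pm1}]/(f_0,tf_0')$, and a root of multiplicity $m$ contributes at least $m-1$ to the dimension of the latter.
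\end{proof}

\subsection{The proof of Theorem \ref{thm:Arith}}

By Lemma \ref{lem:size}, we can fix $0<c<1$ so that $|t^n|_R\le N^{0.01}$ for $1\le n\le N_1=\lfloor cN\rfloor$. The \emph{test polynomials} are
\[
t^n\quad(1\le n\le N_1)\qquad\text{and}\qquad Qt^n\quad(1\le n\le JN).
\]
Each of them satisfies $|\psi|_R\le N^{0.01}$.

An \emph{orbit} will mean an orbit of $\Gal(\Qb/L)$ in $R$, and a \emph{divisor} will mean a function $\nu:R\to\Z$ that is constant on orbits. The group $G$ acts on orbits and on divisors. For $\psi\in\Z[t]$ put
\[
\nu[\psi]=\sum_{t\in R}\nu(t)\psi(t)\in O_L,
\]
so that $(g\nu)[\psi]=g(\nu[\psi])$. A divisor, depending on $N$, is \emph{small} if $|\nu[\psi]|_\infty\ll N^{0.92}$ uniformly over all test polynomials $\psi$. We write $\Av_S$ for the average over a finite set $S$. The following two propositions are proved in the next two subsections.

\begin{prop}\label{prop:equi}
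Let $S$ and $S'$ be orbits of roots of $f$, each with at least $N^{0.9}$ elements. For every test polynomial $\psi$ and every $g\in G$,
\[
|\Av_{gS}\psi-\Av_{gS'}\psi|\ll N^{-0.2}(\log N)\,|\psi|_R .
\]
\end{prop}

\begin{prop}\label{prop:rigid}
Let $\nu$ be a small divisor. Suppose either that $\nu$ is $G$-invariant or that its values are $O(1)$. Then $\nu$ is supported on roots of unity.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Arith}]
If an orbit $S$ has fewer than $N^{0.9}$ elements, then its indicator function $1_S$ is small, so $S$ consists of roots of unity. By Lemma \ref{lem:mult}, all other roots of $f$ are therefore simple.

Let $S$ and $S'$ be orbits of roots of $f$ that are not roots of unity. By Dirichlet's approximation theorem there are integers $r$ and $1\le s\le N^{0.1}$ with $\bigl|s|S|-r|S'|\bigr|\ll N^{0.9}$. Let $\nu=s1_S-r1_{S'}$. Then
\[
(g\nu)[\psi]=s|S|\,(\Av_{gS}\psi-\Av_{gS'}\psi)+(s|S|-r|S'|)\Av_{gS'}\psi ,
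\]
which is $O(N^{0.91}\log N)$ by Proposition \ref{prop:equi}. So $\sum_g g\nu$ is small and $G$-invariant, and Proposition \ref{prop:rigid} shows that it vanishes. Hence $S'=gS$ for some $g$, and $|S|=|S'|$. We can now take $r=s=1$. The divisor $1_S-1_{S'}$ is small and has bounded values, so it vanishes and $S=S'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:equi}}

Let $\psi$ be $t^n$ or $Qt^n$. We first construct a space of polynomials that is almost preserved by $\psi$.

\begin{lem}\label{lem:space}
There are monomials $e_i=t^{n_i}$, $1\le i\le d$, with $d\asymp N^{0.9}$ and $|n_i|\ll N$, such that:
\begin{enumerate}
\item no non-trivial $L$-linear combination of the $e_i$ vanishes at any point of $S\cup S'$;
\item the $e_i$ and the $\psi e_i$ together span a subspace of $L[t^{\pm1}]/(f)$ of dimension at most $d+O(N^{0.5})$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $(i,j)\in\Z^2$ with $\omega(i,j)=n$. Choose a fraction $l/m$ in lowest terms with $1\le m\le\sqrt N$ and $|i/N-l/m|\le1/(m\sqrt N)$, and set
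\[
v=(i,j)-\frac lm\,(b,-a),\qquad \Gamma=\Z^2+\Z v\subset\tfrac1m\Z^2 .
\]
Then $[\Gamma:\Z^2]=m$, $\omega(v)=n$, and the first coordinate of $v$ is at most $\sqrt N/m$ in absolute value. The group ring $L[\Gamma]$ contains $L[x^{\pm1},y^{\pm1}]$, and $F$ is absolutely irreducible in it by stable irreducibility. Since $\omega(\Gamma)=\Z$, the rule $u\mapsto t^{\omega(u)}$ defines a homomorphism
\[
L[\Gamma]/(F)\longrightarrow L[t^{\pm1}]/(f).
\]

For positive integers $r,s$ let
\[
B(r,s)=\{u\in\R^2\ :\ -r\le u_1<r,\ \ -sN\le\omega(u)<sN\},
\]
and let $W(r,s)\subset L[\Gamma]/(F)$ be the span of $B(r,s)\cap\Gamma$. We compute its dimension for $r,s\ge s_0$, where $s_0$ is a large constant. Each coset of $\Z^2$ in $\Gamma$ meets $B(r,s)$ in $2r$ vertical columns of $2s$ points. Newton polygons add under multiplication, so a product $FU$ is supported in $B(r,s)$ exactly when $U$ is supported in $\{u:u+\Delta\subset B(r,s)\}$. If $\delta$ is the horizontal width of $\Delta$, each coset meets the latter set in $2r-\delta$ columns. Such a column has $2s-h$ points, where $0\le h\ll1$ depends on the column but not on $r$ or $s$. Therefore
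\[
\dim W(r,s)=2\delta sm+\sum h,
\]
the sum running over $m(2r-\delta)$ columns. In particular,
\begin{equation}\label{eq:growth}
\dim W(r+r',s+s')-\dim W(r,s)\ll m(r'+s').
\end{equation}
The interval $\omega(\Delta)$ has length $\gg N$, and monomials on which $\omega$ varies by less than this length are independent modulo $F$. Covering $B(r,s_0)$ by $O(1)$ such strips shows that $\dim W(r,s_0)\asymp mr$.

Take $r=\lfloor c_1N^{0.9}/m\rfloor$ with $c_1>0$ small. Let the $e_i$ be the images of a basis of $W=W(r,s_0)$ chosen from $B(r,s_0)\cap\Gamma$. The polynomial $\psi$ is the image of an element of $L[\Gamma]$ supported in some $B(r',s')$ with $r'\ll\sqrt N/m$ and $s'\ll1$. So \eqref{eq:growth} gives (2).

Let $U\in L[\Gamma]$ be supported in $B(r,s_0)$ and not divisible by $F$. The common zeros of $U$ and $F$ in the torus $\mathrm{Hom}(\Gamma,\C^*)$ are isolated. By Bernstein's theorem \cite{Bernstein}, their number is at most the mixed area of $\Delta$ and $B(r,s_0)$ relative to $\Gamma$, which is $O(mr)$. This is less than $N^{0.9}$ when $c_1$ is small. Distinct roots of $f$ give distinct points of the torus, and if $U$ vanishes at one point of an orbit, then it vanishes at all of them. This proves (1).
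\end{proof}

For $g\in G$ let $W_g$ be the complex span of the $e_i$, viewed as functions on $gS\cup gS'$. By the lemma and Galois descent,
\[
\dim W_g=d,\qquad \dim(W_g+\psi W_g)\le d+O(N^{0.5}).
\]
Given a real function $\phi$ on $gS\cup gS'$, define a Hermitian product on all functions on this set by
\[
\langle U,U'\rangle_{g,\phi}=\Av_{gS}(U\overline{U'}e^{\phi})+\Av_{gS'}(U\overline{U'}e^{\phi}),
\]
and put
\[
\Phi_g(\phi)=\frac1d\log\det\bigl(\langle e_i,e_j\rangle_{g,\phi}\bigr).
\]
Hadamard's inequality and Lemma \ref{lem:size}(1) give
\begin{equation}\label{eq:upper}
\Phi_g(0)\le O(\log N).
\end{equation}

We claim that, uniformly in $\phi$,
\begin{equation}\label{eq:lower}
\max(\Av_{gS}\phi,\ \Av_{gS'}\phi)\le\Phi_g(\phi)+O(\log N).
\end{equation}
Let $G_0\subset G$ contain $g$ and one embedding from each complex conjugate pair. Put $\phi_g=\phi$, and $\phi_h=0$ for the other $h\in G_0$. The $O_L$-span of the $e_i$ is a lattice of covolume $e^{O(d)}$ in $\prod_{h\in G_0}W_h$, where we use the $e_i$ as coordinates. For any $C>0$, the ellipsoid
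\[
\langle U,U\rangle_{h,\phi_h}\le Cd\exp\Phi_h(\phi_h)
\]
in $W_h$ has volume $(\pi Cd)^d/d!\ge C^d$. For a large constant $C$, Minkowski's theorem thus gives a non-zero $U\in\sum O_Le_i$ whose conjugates $U^h$ lie in these ellipsoids. By concavity of the logarithm,
\[
\Av_{hS}\bigl(\log|U^h|^2+\phi_h\bigr)\le\log(Cd)+\Phi_h(\phi_h).
\]
The values of $U$ on $S$ are non-zero algebraic integers, so $\sum_{h\in G_0}\Av_{hS}\log|U^h|\ge0$. Summing over $h$ and using \eqref{eq:upper} proves the claim for $S$, and the proof for $S'$ is the same.

Now let $\phi=\mathrm{Re}(\zeta\psi)$ with $|\zeta|=1$. For real $\tau$, let $\Pi$ be the orthogonal projection onto $W_g$ for the product $\langle\ ,\ \rangle_{g,\tau\phi}$. We regard functions as multiplication operators and write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Differentiating the determinant twice gives
\[
d\cdot\frac{\partial^2}{\partial\tau^2}\Phi_g(\tau\phi)=\tr(\Pi\phi^2\Pi)-\tr\bigl((\Pi\phi\Pi)^2\bigr)=\|(1-\Pi)\phi\Pi\|_2^2 .
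\]
The operator $(1-\Pi)\psi\Pi$ has rank $O(N^{0.5})$ and operator norm at most $|\psi|_R$. Moreover,
\[
\|(1-\Pi)\overline\psi\Pi\|_2^2=\tr(\Pi|\psi|^2\Pi)-\|\Pi\psi\Pi\|_2^2=\|(1-\Pi)\psi\Pi\|_2^2 .
\]
So the second derivative of $\Phi_g(\tau\phi)$ is $O(N^{-0.4}|\psi|_R^2)$ for all $\tau$. With \eqref{eq:upper} and \eqref{eq:lower} this gives
\begin{align*}
\tau(\Av_{gS}\phi-\Av_{gS'}\phi)&\le\Phi_g(\tau\phi)+\Phi_g(-\tau\phi)+O(\log N)\\
&\le O\bigl(\log N+\tau^2N^{-0.4}|\psi|_R^2\bigr).
\end{align*}
Taking $\tau=N^{0.2}/|\psi|_R$ and varying $\zeta$ proves the proposition.\qed

\subsection{Proof of Proposition \ref{prop:rigid}}

Put $\sigma_n=\nu[t^n]$. For $n>N_1$ we have
\begin{equation}\label{eq:rec}
|\sigma_n|_\infty\ll N^{0.92}+\max_{1\le m<n}|\sigma_m|_\infty .
\end{equation}
For $n\le JN$ this comes from the test polynomial $Qt^{n-\deg Q}$. For $n>JN$ it comes from the multiple of $\wt f$ by a power of $t$ that has degree $n$, since this polynomial vanishes on $R$.

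Every series in $1+TO_L[[T]]$ is a product $\prod_{n\ge1}(1-w_nT^n)$ with $w_n\in O_L$. Apply this to $\prod_t(1-tT)^{\nu(t)}$ and take logarithmic derivatives to get
\begin{equation}\label{eq:witt}
\sigma_n=\sum_{m\mid n}m\,w_m^{n/m},\qquad w_m\in O_L .
\end{equation}

If $\epsilon$ is a primitive central idempotent of $\Q[G]$, then $|G|\epsilon\nu$ again satisfies the hypotheses, and these divisors sum to $|G|\nu$. So we may assume that all $\sigma_n$ lie in $V=\epsilon L$. The complex irreducible constituents of $V$ are Galois conjugate, and we distinguish two cases according to their dimension. A non-zero $G$-invariant divisor falls under the first.

\medskip
\noindent\textbf{The constituents have dimension one.} The $\sigma_n$ lie in the maximal abelian subfield $L'$ of $L$, and by \eqref{eq:witt} so do the $w_n$. Let $\varphi\in\Gal(L'/\Q)$ be a Frobenius element at a prime $p$, so that $\varphi(w)\equiv w^p$ modulo every prime above $p$, for $w\in O_{L'}$. Taking $p$-th powers repeatedly gives $\varphi(w)^{p^{i-1}}\equiv w^{p^i}$ modulo $p^{i-c_p}$. Here $c_p$ is a constant that is $0$ for unramified $p$. By \eqref{eq:witt},
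\begin{equation}\label{eq:gauss}
\sigma_n\equiv\varphi(\sigma_{n/p})\pmod{p^{\,\ord_p(n)-c_p}}\qquad\text{for }p\mid n .
\end{equation}

Let $\varphi_p\in\Q[\Gal(L'/\Q)]$ be the average of all Frobenius elements at $p$, and extend $m\mapsto\varphi_m$ to a completely multiplicative function. Each character of $\Gal(L'/\Q)$ sends $\varphi_m$ to the value at $m$ of the associated primitive Dirichlet character. So $\varphi_m$ is periodic in $m$, and in particular has bounded denominators. Being an average of automorphisms, it does not increase $|\cdot|_\infty$. With $\mu$ the M\"obius function, set
\[
b_n=\sum_{m\mid n}\mu(m)\varphi_m\sigma_{n/m},\qquad\text{so that}\qquad \sigma_n=\sum_{m\mid n}\varphi_{n/m}b_m .
\]
Pairing the terms $m$ and $mp$ and using \eqref{eq:gauss}, we find a fixed integer $c_0\geq 1$ with $c_0b_n\in nO_L$ for all $n$. Hence $b_n=0$ whenever $|b_n|_\infty<n/c_0$.

We show by induction that $b_n=0$ for $N_1<n\le N^3$. Recall that integers up to $N^3$ have $N^{o(1)}$ divisors. For $m\le N_1$ this gives $|b_m|_\infty\le N^{0.93}$. Suppose $b_m=0$ for $N_1<m<n$. Then $|\sigma_m|_\infty\le N^{0.94}$ for all $m<n$. By \eqref{eq:rec}, $|\sigma_n|_\infty\ll N^{0.94}$, so $|b_n|_\infty\le N^{0.95}<n/c_0$ and $b_n=0$.

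For $n\le N^3$ the sequence $\sigma_n$ thus agrees with $\sum_{m\mid n,\,m\le N_1}\varphi_{n/m}b_m$. This is a sum of $N_1$ periodic sequences with periods $O(N)$, hence a linear combination of $O(N^2)$ sequences $\zeta^n$ with $\zeta$ a root of unity. Since $\sigma_n=\sum\nu(t)t^n$, a Vandermonde determinant shows that $\nu$ is supported on roots of unity.

\medskip
\noindent\textbf{The constituents have dimension at least two.} Here $\nu$ has bounded values, and we will show that $\nu=0$. We need two lemmas. The first is a standard discriminant estimate.

\begin{lem}\label{lem:energy}
We have $\sum_{n\le N^{0.93}}|\sigma_n|_\infty^2/n\ll N\log N$.
\end{lem}

\begin{proof}
It suffices to treat the indicator function of a union $T$ of orbits. By Lemma \ref{lem:size} there is $\rho=N^{-C/N}$, with $C$ constant, such that $|\rho t|\le1-1/N$ on $R$. Since $|z-z'|\le|1-z\overline{z'}|$ in the unit disc,
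\begin{align*}
\sum_{n\ge1}\frac{\rho^{2n}}n\Bigl|\sum_{t\in gT}t^n\Bigr|^2&=-\sum_{t,t'\in gT}\log|1-\rho^2t\overline{t'}|\\
&\le-\sum_{t\ne t'\in gT}\log|t-t'|+O(N\log N).
\end{align*}
Sum over $g\in G$. The product of all the differences $t-t'$ that occur is a non-zero integer, and $\rho^{2n}\ge1/2$ for $n\le N^{0.93}$.
\end{proof}

Choose $g_0\in G$ that is not scalar on one, hence on any, constituent of $V$. Let $\mathcal P$ be the set of unramified primes whose Frobenius class contains $g_0$. The next argument is a simple case of Ekedahl's sieve \cite{Ekedahl}.

\begin{lem}\label{lem:sieve}
Let $0\ne w\in V\cap O_L$ with $|w|_\infty\le N$, and let $0<X\le N$. There are $O((1+X)\log N)$ primes $p\in\mathcal P$ such that $w^p\equiv u\pmod{pO_L}$ for some $u\in O_L$ with $|u|_\infty\le X$.
\end{lem}

\begin{proof}
For $v\in L$ put $\beta(v)=\sum_{g\in G}g(v)\,g_0g(w)$. Suppose that $\beta$ takes only rational values. Then $\beta(v)=\mathrm{Tr}_{L/\Q}(vu_0)$ for some $u_0\in L$, and independence of the embeddings gives $g^{-1}g_0g(w)=u_0$ for all $g$. So $g_0$ acts on the $G$-module generated by $w$ as the average of its conjugacy class does. By Schur's lemma it is scalar on a constituent of $V$, contrary to our choice.

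Hence $\beta(v)\notin\Q$ for some $v$ in a fixed basis of $O_L$. Given $p$ and $u$ as in the statement, let $\mathfrak p$ be a prime above $p$ with Frobenius element $g_0$. Then $g(u)\equiv g(w)^p\equiv g_0g(w)$ modulo $\mathfrak p$ for all $g$. So $\mathfrak p$ divides $\beta(v)-j$, where $j=\mathrm{Tr}_{L/\Q}(vu)$. There are $O(1+X)$ possible integers $j$. For each, $\beta(v)-j$ is non-zero and has norm $N^{O(1)}$, so it has $O(\log N)$ prime factors.
\end{proof}

Let $\cN$ be the set of $n\le N_1$ such that $w_n\ne0$ and $w_m=0$ for every proper divisor $m$ of $n$. Suppose first that $\cN$ is empty, so that $w_n=\sigma_n=0$ for $n\le N_1$. If $n>N_1$ and $w_m=0$ for all $m<n$, then \eqref{eq:rec} and \eqref{eq:witt} give $|nw_n|_\infty\ll N^{0.92}$, so $w_n=0$. Thus all $\sigma_n$ vanish and $\nu=0$.

Suppose then that $\cN$ is not empty. For $n\in\cN$ we have $\sigma_n=nw_n$, so $w_n\in V$ and $n\le|\sigma_n|_\infty\ll N^{0.92}$. By Lemma \ref{lem:energy},
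\begin{equation}\label{eq:sparse}
\sum_{n\in\cN}n\ll N\log N .
\end{equation}

\medskip
\noindent\emph{Claim.} Let $n\in\cN$ and $N^{0.96}\le nT\le N_1$. There are $\gg T/\log N$ primes $p\in(T/2,T]$ with $p\nmid n$ such that $mp\in\cN$ for some divisor $m$ of $n$.
\medskip

Indeed $T\gg N^{0.04}$, and by Chebotarev's theorem the interval contains $\gg T/\log N$ primes $p\in\mathcal P$ not dividing $n$. If $w_{mp}=0$ for all proper divisors $m$ of $n$, then \eqref{eq:witt} gives
\[
\sigma_{np}/n=w_n^p+pw_{np},\qquad |\sigma_{np}/n|_\infty\ll TN^{-0.04}.
\]
By Lemma \ref{lem:sieve} this happens for only $o(T/\log N)$ of these primes. For each of the others, $w_{mp}\neq0$ for a proper divisor $m$ of $n$, so some divisor of $mp$ lies in $\cN$. It cannot divide $m$, so it is a multiple of $p$. This proves the claim.

Let $n_0$ be the least element of $\cN$, and apply the claim to $n_0$ and $T_0=N_1/n_0$. We get $\gg T_0/\log N$ primes $p$ and distinct elements $m_pp\in\cN$ with $m_p\mid n_0$. By \eqref{eq:sparse}, the average of $m_pp$ over these primes is $O(n_0\log^2N)$. Also by \eqref{eq:sparse}, $|\cN|\ll T_0\log N$. Each element of $\cN$ has $O(1)$ prime factors larger than $T_0/2$, so on average these primes divide $O(\log^2N)$ elements of $\cN$. We can therefore fix $p$ such that $m_pp\ll n_0\log^2N$ and $p$ divides $O(\log^2N)$ elements of $\cN$.

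Apply the claim again, to $n=m_pp$ and $T=T_0N^{-0.02}$. This is allowed because $n_0\le n\ll n_0\log^2N$. We get $\gg N^{0.03}$ distinct elements $mq\in\cN$ with $m\mid m_pp$ and $q\le T$. One of them is not divisible by $p$, and for it
\[
mq\le m_pT\ll n_0N^{-0.02}\log^2N .
\]
This contradicts the minimality of $n_0$, and completes the proof.\qed

%%%%%%%%%%%%%%%%%%%%
\section{Trace fields of Dehn fillings}\label{sec:Trace}
%%%%%%%%%%%%%%%%%%%%

We return to the notation of \S\ref{sec:Curves}, and discard finitely many slopes whenever convenient.

\subsection{Proof of Theorem \ref{thm:Main}}\label{ssec:main}

Enlarge $L$ so that it contains $k$, a field of definition for $x$ and $y$, and the roots of unity of order dividing the exponent of $\Lambda/H$. Given $\gam=e\gam'$, write $\xi_{\gam'}=x^by^{-a}$. Then $a$ and $b$ are coprime, and $N=\max(|a|,|b|)\asymp\|\gam\|$. Choose $e$-th roots of unity $\tau_1,\tau_2$ with $\tau_1^b\tau_2^{-a}=\zeta_e$. The map
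\[
t\longmapsto(\tau_1t^a,\tau_2t^b)
\]
is an isomorphism over $L$ from $\Gm$ to the coset $x^by^{-a}=\zeta_e$. By \eqref{eq:eta} and $(\dagger)$, it identifies $Z_\gam$ with the set of roots of $F(\tau_1t^a,\tau_2t^b)$ that are not roots of unity. Only finitely many polynomials $F(\tau_1x,\tau_2y)$ occur, and they are tempered and stably irreducible by Lemma \ref{lem:F}. By Theorem \ref{thm:Arith}, $Z_\gam$ is a single orbit of $\Gal(\Qb/L)$. This proves (1).

The function $\eta_\gam-1$ has $\|\gam\|/e$ zeros, counted with multiplicity. The multiplicity of a zero $z$ is $1+\ord_z(d\xi_\gam/\xi_\gam)$. The form $d\xi_\gam/\xi_\gam$ is linear in $\gam$, so at each torsion point its order takes a single value for all but finitely many slopes. There is a subgroup of finite index in $H$ such that the class of $\gam$ modulo it determines $e$, the class of $\gam'$ in $\Lambda/H$, and the values of $\eta_\gam$ at the torsion points. This class therefore determines the total multiplicity $m(\gam)$ of the torsion zeros.

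The points of $Z_\gam$ are conjugate, so they have a common multiplicity. This multiplicity is $1$, because $d\xi_\gam/\xi_\gam$ has boundedly many zeros. Hence
\begin{equation}\label{eq:count}
|Z_\gam|=\|\gam\|/e-m(\gam).
\end{equation}

The conjugates of $\eta_\gam$ over $k$ are multiples of $\eta_\gam$ by roots of unity. If there are $r$ of them, the $\Gal(\Qb/k)$-orbit of $z_\gam$ is a disjoint union of $r$ conjugates of $Z_\gam$. By \eqref{eq:eta}, $\iota Z_\gam$ is the non-torsion part of $\{\zeta_e^2\eta_\gam=1\}$. So the orbit is preserved by $\iota$ if $\zeta_e^2\eta_\gam$ is conjugate to $\eta_\gam$, and is otherwise disjoint from its image. Put $j=2$ in the first case and $j=1$ in the second. Since $\chi_\gam$ lies on no other conjugate of $Y$, we have $k\subset k_\gam$ and
\begin{equation}\label{eq:degree}
[k_\gam:\Q]=[k:\Q]\,\frac rj\,|Z_\gam| .
\end{equation}
The functions $\xi_\alpha$ with $\alpha\in H$ are defined over $k$, so $r$ and $j$ depend only on the class of $\gam'$ in $\Lambda/H$. If $e=1$, then $r=1$ and $j=2$. Now \eqref{eq:count} and \eqref{eq:degree} give (2).\qed

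\subsection{Proof of Theorem \ref{thm:Galois}}

Keep the notation of \S\ref{ssec:main}. Let $\mathcal G$ be the permutation group induced by $\Gal(\Qb/L)$ on $\Omega_\gam$. It is a subquotient of $\mathcal G_\gam$, and it is transitive of degree $\asymp N$. For $\chi\in\Omega_\gam$ let $t_\chi$ be the parameter of a point of $Z_\gam$ above $\chi$. It is determined by $\chi$ up to inversion. It is an algebraic unit, so by Lemma \ref{lem:size}(1) its logarithmic Weil height satisfies
\begin{equation}\label{eq:height}
0<h(t_\chi)\ll(\log N)/N .
\end{equation}

We use two lower bounds for heights. By Amoroso--Zannier \cite{AZ}, non-zero algebraic numbers that are not roots of unity, and have bounded degree over the maximal abelian extension of $L$, have height bounded away from $0$. By Amoroso--David \cite{AD}, if $\alpha_1,\dots,\alpha_j$ are multiplicatively independent and generate a field of degree $n$ over $\Q$, then
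\[
h(\alpha_1)\cdots h(\alpha_j)\ge c_j\,n^{-1}(\log 3n)^{-\kappa_j},
\]
where $c_j,\kappa_j>0$ depend only on $j$.

\begin{lem}\label{lem:indep}
If $\chi\ne\chi'$, then $t_\chi$ and $t_{\chi'}$ are multiplicatively independent.
\end{lem}

\begin{proof}
The two numbers are conjugate, so they have the same non-zero height. A dependence would thus give $t_{\chi'}=\zeta t_\chi^{\pm1}$ with $\zeta$ a root of unity. Then there are points $z,z'\in D$ above $\chi,\chi'$ with $\xi(z')=\tau\xi(z)$ for a torsion point $\tau$ of $\Gm^2$, and $\tau\neq1$ by $(\dagger)$. By Lemma \ref{lem:F} and B\'ezout's theorem, the curve $F=0$ meets its translate by $\tau$ in $O(1)$ points. So $t_{\chi'}$ has bounded degree over a cyclotomic extension of $L$. This contradicts \eqref{eq:height} and \cite{AZ}.
\end{proof}

For fixed $j$, \eqref{eq:height} and \cite{AD} give the following.

\medskip
\noindent $(\ddagger)$ If $t_{\chi_1},\dots,t_{\chi_j}$ are multiplicatively independent, then the $\mathcal G$-orbit of $(\chi_1,\dots,\chi_j)$ has at least $N^{j-o(1)}$ elements.
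\medskip

\noindent By the case $j=2$ and Lemma \ref{lem:indep}, the orbits of a point stabilizer on the remaining points have size at least $N^{1-o(1)}$. Hence so does every block of $\mathcal G$ with more than one point.

To prove (1), let $B$ be a minimal such block, possibly all of $\Omega_\gam$. Its stabilizer induces a primitive group $\mathcal H$ on $B$. The stabilizer of $B$ in $\Gal(\Qb/L)$ acts through a finite group on the span of the $t_\chi$, $\chi\in B$, in $\Qb^*\otimes\Q$. There it permutes $|B|$ distinct lines transitively. Finite subgroups of $\GL_3(\Q)$ have bounded order, so the span has dimension at least $4$. By $(\ddagger)$,
\[
\frac{|\Omega_\gam|}{|B|}\,|\mathcal H|\ge N^{4-o(1)},\qquad\text{and so}\qquad|\mathcal H|\ge N^{4-o(1)} .
\]
By P\'alfy and Wolf \cite{Palfy,Wolf}, a solvable primitive group of degree $n$ has order at most $n^{13/4}$. So $\mathcal H$ is not solvable, and neither is $\mathcal G_\gam$.

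For (2) we use inertia groups, as in Osada's work on trinomials \cite{Osada}. With good reduction we may take $L=\Q$ in \S\ref{ssec:main}, and $\tau_1,\tau_2=\pm1$. Then $\Omega_\gam$ is the set of all conjugates of $\chi_\gam$, and $\mathcal G=\mathcal G_\gam$. An inertia element at a prime above $p$ fixes each root of $F(\tau_1t^a,\tau_2t^b)$ whose reduction is a simple root. By Lemma \ref{lem:mult} it moves $O(1)$ points of $\Omega_\gam$, uniformly in $p$. Since $\Q$ has no non-trivial unramified extension, these elements generate $\mathcal G$. None of them can move a block of size $N^{1-o(1)}$, so $\mathcal G$ is primitive. By Jordan's theorem \cite[\S 3.3]{DM}, a primitive group with a non-trivial element of bounded support contains the alternating group once its degree is large.\qed

%%%%%%%%%%%%%%%%%%%%
\section{Quaternion algebras and Theorem \ref{thm:Ram}}\label{sec:Ram}
%%%%%%%%%%%%%%%%%%%%

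Let $M=S^3\smallsetminus K$, and let $Y$ be the image of the given $\SL_2(\C)$ canonical component. The hypothesis of Theorem \ref{thm:Ram} says that $\Lambda/H$ is cyclic. We will construct a $p$-adic point of $Z_\gam$ at which $A$ is a division algebra, and then apply Theorem \ref{thm:Main}. Throughout, $p$ is a sufficiently large prime.

\subsection{}

We recall from \cite[\S 4]{CRS} that $A$ has a Hilbert symbol $(\kappa,\beta)$ with $\kappa=\tr^2(\mu)-4$. Each of the finitely many points $P\in\wt C$ over which $A$ does not extend lies over a reducible character. At such a point $\ord_P\beta$ is odd, and $\kappa(P)$ is a non-zero non-square in the residue field. Fix a local parameter $s$ at $P$ defined over that field. We may assume that $\kappa(P)$, the leading coefficient of $\beta$ in $s$, and the eigenvalues of $\mu$ at $P$ are units above $p$.

Let $p\in S_K$, and extend the corresponding embedding of the field of constants to an embedding $\Qb\subset\Qb_p$. The curve $\wt C$ has a smooth model over $\Z_p$ on which the divisors of $\kappa$ and $\beta$ are horizontal, and distinct points of their supports have distinct reductions. By \cite[Thm.\ 3.1(6)]{CRS}, $A$ extends over this model away from the closures of the points $P$. Since $\mathrm{Br}(\Z_p)=0$, a point of $\wt C(\Q_p)$ at which $A$ is a division algebra has the same reduction as some $P$. This $P$ is rational over $\Q_p$, and $\kappa(P)$ is not a square modulo $p$, for otherwise the algebra would split.

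Conversely, suppose that $P\in\wt C(\Q_p)$ and that $\kappa(P)$ is not a square modulo $p$. The formula for the non-dyadic Hilbert symbol gives:

\medskip
\noindent $(*)$ If $E/\Q_p$ is totally ramified and $s_0\in E$ is sufficiently small with $\ord_E(s_0)$ odd, then $A$ is a division algebra over $E$ at the point near $P$ with parameter $s_0$.
\medskip

\noindent In particular $p\in S_K$. So if some $P$ exists, Chebotarev's theorem shows that $S_K$ has positive density.

\subsection{}

Fix $p\in S_K$ and $P$ as above, and let $\delta=\sqrt{\kappa(P)}$. An eigenvalue of $\mu$ is a convergent power series in $s$ over the unramified quadratic extension $\Q_p(\delta)$. Choosing one gives a non-constant analytic map $s\mapsto z(s)$ from a small disc to $D$. For $\alpha\in H$, the series $\xi_\alpha(z(s))$ is inverted by the non-trivial automorphism of $\Q_p(\delta)$. Since $P$ is reducible, $\xi_\lambda(z(0))=1$. So the numbers $\xi_\alpha(z(0))$, $\alpha\in\Lambda$, are all units, and their reductions define a homomorphism $\bar\xi:\Lambda\to\overline{\F}_p^*$. Shrink the disc so that $z(s)$ is not a torsion point for $s\neq0$, and so that
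\begin{equation}\label{eq:close}
\xi_\alpha(z(s))\equiv\xi_\alpha(z(0))\pmod p\qquad\text{for all }\alpha\in\Lambda .
\end{equation}

We first choose the slope $p$-adically. For $\alpha\in H$ let
\[
g_\alpha(s)=\delta^{-1}\log_p\xi_\alpha(z(s))\in\Q_p[[s]],
\]
and extend linearly to $H\otimes\Z_p=\Lambda\otimes\Z_p$. The series $g_\mu$ and $g_\lambda$ are linearly independent. Otherwise $d\xi_\mu/\xi_\mu$ and $d\xi_\lambda/\xi_\lambda$ would have a constant ratio, which is rational by comparison of residues, contrary to \S\ref{ssec:facts}(a). So there is a basis $\alpha_1,\alpha_2$ of $H\otimes\Z_p$ with
\[
g_{\alpha_2}/g_{\alpha_1}=cs^r+\cdots,\qquad c\ne0,\quad r\ge1 .
\]
Fix a large integer $j$ prime to $2r$. Let $\mathcal U$ be the open set of unit multiples of the vectors $\alpha_2+\varepsilon\alpha_1$ with $\ord_p(\varepsilon/c)=j$. For $\alpha\in\mathcal U$, the Newton polygon of $g_\alpha/g_{\alpha_1}$ begins with a segment of length $r$ and slope $-j/r$. So $g_\alpha$ has a zero $s_0$ that generates a totally ramified extension $E$ of degree $r$, and $\ord_E(s_0)=j$ is odd.

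Next we choose the slope away from $p$. As $\Lambda/H$ is cyclic of order prime to $p$, there is a homomorphism $\theta:\Lambda\to\overline{\F}_p^*$ with kernel $H$. The image of $\bar\xi/\theta$ is finite cyclic, so its kernel contains a primitive vector $\gam_1\in\Lambda$. The order $e$ of $\bar\xi(\gam_1)$ is then the order of $\gam_1$ in $\Lambda/H$. Let $n$ be an integer prime to $p$ that kills $\theta$ and $\bar\xi$. After multiplying $\gam_1$ by an integer prime to $n$, we may assume that $\bar\xi(\gam_1)$ is the reduction of $\zeta_e$.

Every vector that is primitive modulo an integer is the reduction of infinitely many primitive vectors. So there are infinitely many primitive $\gam'\in\Lambda$ with $\gam'\equiv\gam_1\pmod{n\Lambda}$ and $\gam'\in\mathcal U$. For each of them $\gam=e\gam'$ is a slope with $e(\gam)=e$. Let $s_0$ be the zero of $g_{\gam'}$ found above, and let $z=z(s_0)$.

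The number $\xi_\gam(z(0))\in\Q_p(\delta)$ reduces to $1$, so $\xi_\gam(z)\equiv1\pmod p$ by \eqref{eq:close}. Its logarithm vanishes, so $\xi_\gam(z)=1$. Then $\xi_{\gam'}(z)$ is an $e$-th root of unity with the same reduction as $\zeta_e$, so it equals $\zeta_e$. Thus $z$ is algebraic and lies in $Z_\gam$.

By Theorem \ref{thm:Main}, for all but finitely many of these slopes, the point of $\wt C(E)$ with parameter $s_0$ is Galois conjugate to the character of a lift to $\SL_2(\C)$ of the holonomy of $M_\gam$, viewed as a representation of the knot group. Two such lifts differ by signs, so they have the same trace field and quaternion algebra. By $(*)$, this trace field has an embedding in $E$ under which the algebra remains a division algebra. It therefore ramifies at a place above $p$, which proves Theorem \ref{thm:Ram}.\qed

%%%%%%%%%%%%%%%%%%%%
\section{The figure-eight knot}\label{sec:Fig8}
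%%%%%%%%%%%%%%%%%%%%

For the figure-eight knot, all irreducible characters lie on the canonical component and $k=\Q$ \cite[\S 7]{CRS}. The eigenvalues $m$ and $l$ of $\mu$ and $\lambda$ satisfy
\[
l+l^{-1}=m^4-m^2-2-m^{-2}+m^{-4};
\]
see \cite{CCGLS}. Put $x=m^2=\xi_\mu$ and $y=-l$. Since $\lambda$ is null-homologous, $y+y^{-1}$ is a function on $Y$. As $y^2=\xi_\lambda$, it follows that $y\in\Q(D)$. The relation between $x$ and $y$ is
\[
F=y+y^{-1}+x^2-x-2-x^{-1}+x^{-2}=0 .
\]
In particular $y(z_0)=1$, so $y=\xi_{\lambda/2}$. With $u=x+x^{-1}$, the relation can be written in either of the forms
\begin{equation}\label{eq:fig8}
\frac{(y-1)^2}y=-(u-2)(u+1),\qquad\frac{(y+1)^2}y=-(u+2)(u-3).
\end{equation}
Thus $\C(D)$ is generated over $\C(x)$ by a square root of $(x^2+x+1)(x^2-3x+1)$. The zeros and poles of $x$ and $y$ are four points, at which $(\ord x,\ord y)=(\pm1,\pm2)$. It follows that
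\[
\|p\mu+q\lambda\|=|p+4q|+|p-4q|=2\max(|p|,4|q|).
\]

\begin{lem}\label{lem:fig8good}
The lattice $\Lambda$ has basis $\mu,\lambda/2$, and $M$ has good reduction.
\end{lem}

\begin{proof}
If $x^iy^j$ is an $\ell$-th power for a prime $\ell$, then $\ell$ divides $i\pm2j$. For odd $\ell$ this gives $\ell\mid i,j$. For $\ell=2$ it shows that $i$ is even. By \eqref{eq:fig8}, $y$ agrees with $x^2+x+1$ modulo squares. Neither $x^2+x+1$ nor $x^2-3x+1$ is a square in $\C(x)$, so $y$ is not a square in $\C(D)$. Hence $j$ is even too, and this proves the first statement.

Modulo any prime, the Newton polygon of $F$ has vertices $(\pm2,0)$ and $(0,\pm1)$. Its only non-trivial decomposition into lattice summands is as a sum of two primitive segments. A product of two binomials with these Newton polygons is supported on the vertices, but $F$ contains the term $-x$. So the reduction is absolutely irreducible. Finally, the differences of the exponents of $x$, $x^2$ and $y$ span $\Z^2$.
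\end{proof}

\begin{lem}\label{lem:fig8tors}
There are six torsion points on $D$: two with $(x,y)=(1,1)$, two with $(x,y)=(-1,-1)$, and one each with $(x,y)=(\zeta_3^{\pm1},1)$. If $q\ne0$, then $d\xi_\gam$ does not vanish at any of them.
\end{lem}

\begin{proof}
At a torsion point, \eqref{eq:fig8} shows that every conjugate of $u$ satisfies $-2\le u\le2$ and $(u-2)(u+1)\ge0$. If $u\ne2$, all conjugates of the algebraic integer $(u+1)(u+2)$ lie in $[-1/4,0]$, so it vanishes. This gives the stated values of $(x,y)$. The map $x$ is branched over $\zeta_3^{\pm1}$ and not over $\pm1$. By \eqref{eq:fig8}, the ratio of $dy/y$ to $dx/x$ at the three kinds of points is $\pm\sqrt{-3}$, $\pm\sqrt5$ and $\infty$ respectively. The last statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fig8}]
If $p$ is odd, then $\eta_\gam=x^py^{2q}$ has degree $2n$. It equals $1$ at the two points over $(1,1)$, and also at the points over $(\zeta_3^{\pm1},1)$ when $3\mid p$. If $p$ is even, then $\eta_\gam=-x^{p/2}y^q$ has degree $n$. It equals $1$ at the two points over $(-1,-1)$ when $4\mid p$. In either case there are no other torsion zeros of $\eta_\gam-1$, and these zeros are simple by Lemma \ref{lem:fig8tors}. In \eqref{eq:degree} we have $r=1$ and $j=2$, so \eqref{eq:count} gives (1).

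Part (2) follows from Lemma \ref{lem:fig8good} and Theorem \ref{thm:Galois}.

For (3), every $\PSL_2(\C)$ representation of a knot group lifts to $\SL_2(\C)$. So an irreducible character of $M_\gam$ lies on $Y$, under a zero of $\xi_\gam-1=\eta_\gam-1$. The only torsion zeros are $z_0$ and its complex conjugate. These give faithful representations of the knot group, which do not factor through $\pi_1(M_\gam)$. So the character lies in $\Omega_\gam$, and Theorem \ref{thm:Main} applies.
\end{proof}

\end{document}
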